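\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\title{\bf Extremal Transitions and the Existence of Mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{plan}{Plan of the paper}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\bV}{\mathbf V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\pt}{\mathrm{pt}}
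\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\pa}{\partial}
\newcommand{\corr}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a Calabi-Yau 3-fold has a mirror family, then so does every 3-fold obtained from it by a conifold transition or a primitive Type II transition. The same holds for the del Pezzo and conic bundle transitions that we call simple, primitive or not. The new mirror is a degeneration of the old one. This establishes a Hodge-theoretic form of Morrison's conjecture for these transitions, with no toric hypothesis.
\end{abstract}

\tableofcontents

\section{Introduction}

Reid \cite{Re} proposed to organize the many families of Calabi-Yau 3-folds by surgery. The basic surgery is an \emph{extremal transition} $X\searrow Y$: a crepant birational contraction $X\to Y_0$, followed by a projective smoothing of $Y_0$ to $Y$. This suggests proving mirror symmetry by transport, that is, checking it for a few 3-folds and then carrying it along transitions. Morrison \cite{Mo} conjectured how the transport should work. If $X$ has a mirror $X^\vee$, then $Y$ should have a mirror $Y^\vee$, obtained by degenerating $X^\vee$ and resolving.

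Much is known about the Gromov-Witten side of this program. Li-Ruan \cite{LR} treated conifold transitions, and Lee-Lin-Wang \cite{LLW} and Iritani-Xiao \cite{IX} recast the result in terms of the quantum connection. Mi \cite{Mi} studied the contraction of a cubic surface. He conjectured that, for every primitive transition, the quantum $D$-module of $Y$ is recovered from that of $X$ by analytic continuation, passage to monodromy invariants and restriction. Mi-Shoemaker \cite{MS} treated toric examples, and Lee-Wang-Wang \cite{LWW} proved a limit formula for all primitive Type II transitions.

These theorems compare power series, and do not produce a mirror of $Y$. The place where $Y$ appears is described by transcendental equations, and lies outside the region where mirror symmetry for $X$ is given. One has to show that it is an algebraic locus in the moduli of $X^\vee$, and that it carries a family of Calabi-Yau 3-folds with the right periods. Earlier constructions of mirror transitions, such as \cite{BCKS,BK}, rely on an explicit toric description. Here we assume only that a mirror of $X$ exists.

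A \emph{mirror family} of $X$ is an algebraic family of Calabi-Yau 3-folds, possibly with canonical singularities, whose periods reproduce the genus zero potential of $X$ (Definition~\ref{mirror}). A transition is \emph{simple} if it contracts disjoint del Pezzo surfaces and rational conic bundles $E_j$, and $Y$ degenerates to $X\cup\bigcup V_j$, where each $V_j$ is a del Pezzo 3-fold or a quadric fibration of Picard number two (Definition~\ref{simple}). Mi's cubic transitions are simple. Our main result is the following.

\begin{thmx}[=Theorem \ref{main}]\label{A}
Let $X\searrow Y$ be a conifold transition, a primitive Type II transition, or a simple transition of Calabi-Yau 3-folds. If $X$ has a mirror family, then $Y$ has a mirror family. Up to birational equivalence, its members are Calabi-Yau degenerations, with canonical singularities, of members of the mirror family of $X$.
\end{thmx}

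The conclusion has the same form as the hypothesis, so the theorem can be iterated. It gives a mirror for every 3-fold reached by such transitions from a Batyrev hypersurface whose divisor classes are toric (Corollary~\ref{chain}). Neither the contractions nor the smoothings need be toric.

The Gromov-Witten input is a form of Mi's conjecture that keeps track of convergence, poles and vanishing periods. Write $F^X$ for the genus zero potential and $\Pi^X$ for the vector of components of the $J$-function.

\begin{thmx}[=Theorems \ref{conifold} and \ref{global}]\label{B}
Let $X\searrow Y$ be as in Theorem~\ref{A}, and suppose that $F^X$ converges. Then $F^Y$ converges. Moreover, $\Pi^X$ continues as a solution of a meromorphic system to a divisor, where it has a finite limit and a monodromy $g$. For a suitable isotropic subspace $I\subset\im(g-1)$, the image of this limit in $I^\perp/I$ is $\Pi^Y$.
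\end{thmx}

For the divisorial transitions, the proof rests on a description of the \emph{local model}. It consists of $P=\PP(K_E\oplus\cO)$ and the 3-fold $V$. Let $F_P$ and $F_V$ count rational curves through points, with $p$ recording the number of points.

\begin{thmx}[=Theorems \ref{periods} and \ref{locus}]\label{C}
Regard $w=\pa_pF_P$ and $p$ as the coordinates on $H^0(E)$ and $H^4(E)$. Then the periods of $F_P$ solve a linear system built from the big quantum product of $E$. The transition locus $w=\pa_pF_V$ lies in the discriminant of quantum multiplication by the Euler vector field of $E$.
\end{thmx}

The system in Theorem~\ref{C} is an inhomogeneous form of Dubrovin's system of odd periods \cite{Du}. At $p=0$ its relation to local invariants is known \cite{IMM}, and $w$ is the Wilson loop of the physics literature \cite{HKKW}. The last assertion reinterprets formulas for del Pezzo 3-folds in terms of a hyperplane section, due to Brugall\'e-Georgieva \cite{BG}, Zahariuc \cite{Za} and Nguyen \cite{Ng}.

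To deduce Theorem~\ref{A}, we show that the period map of $X^\vee$ has no infinitesimal symmetries. As in Cartan's method of equivalence, its differential invariants then give algebraic coordinates on the moduli space. The mirror map therefore extends wherever the quantum connection does. The monodromy $g$ becomes a Galois automorphism, and the transition locus lies in its fixed set, which is algebraic.

The result has limits. Type III transitions and non-primitive divisorial transitions are covered only when they are simple. We work with complex variations of Hodge structure, and make no claim about integral structures, the exchange of Hodge numbers, or the smoothness of $Y^\vee$. We do not address the passage from $Y$ back to $X$.

\begin{plan}
Section 2 fixes the language and proves Theorem~\ref{B} for conifold transitions. Section 3 studies the local model and proves Theorem~\ref{C}. Section 4 completes the proof of Theorem~\ref{B}, and Section 5 proves Theorem~\ref{A}. A Calabi-Yau 3-fold is a projective 3-fold with canonical singularities, $K\sim0$ and $h^1(\cO)=0$; the 3-folds $X$ and $Y$ are smooth. Cohomology has complex coefficients, curve classes are taken modulo torsion, and all invariants have genus zero.
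\end{plan}

\section{Period Vectors and Conifold Transitions}

\subsection{Potentials and period vectors}

The potential of $X$ is
\[F^X(\omega)=\frac{\omega^3}{6}+\sum_{\beta\ne0}N^X_\beta e^{\omega\cdot\beta},\qquad\omega\in H^2(X).\]
We say that it \emph{converges} if it converges absolutely on a nonempty open set. The largest such set $\cD$ is convex and stable under subtracting nef classes. The \emph{period vector} is
\[\Pi^X=\bigl(1,\ \omega,\ \pa F^X,\ 2F^X-\omega\cdot\pa F^X\bigr)\in\bV=\CC\oplus H^2(X)\oplus H^2(X)^*\oplus\CC.\]
Up to sign, these are the components of the small $J$-function at $z=1$. They are linearly independent, by the hard Lefschetz theorem applied to their leading terms.

Give $\bV$ coordinates $(a_0,a,b,b_0)$ and the symplectic form $da_0\wedge db_0+\sum da_i\wedge db_i$. Then $\langle\Pi^X,d\Pi^X\rangle=0$, so $\Pi^X$ traces out a Legendrian submanifold $\cL^X\subset\PP(\bV)$. Two Legendrian germs are \emph{equivalent} if a linear symplectic isomorphism identifies them. Adding a polynomial of degree at most two to a potential gives an equivalent germ.

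A \emph{period} is a linear function on $\bV$, which we usually evaluate on the period vector. We identify periods with vectors by the symplectic form, and say that two periods \emph{commute} if they are orthogonal.

\subsection{Continuations and reductions}

\begin{definition}\label{continuation}
A \emph{continuation} of $\Pi^X$ is a connected complex manifold $M$ with a multivalued holomorphic map $\Pi:M^\circ\to\bV$, where $M^\circ$ is the complement of a proper analytic subset, such that:
\begin{enumerate}
\item some branch of $\Pi$ equals $\Pi^X$ under an identification of open subsets of $M$ and $\cD$;
\item there is a multivalued holomorphic $R:M^\circ\to\Sp(\bV)$ for which $R^{-1}\Pi$ and $R^{-1}dR$ are single-valued and meromorphic on $M$.
\end{enumerate}
\end{definition}

The monodromy of a continuation is linear and symplectic. Write $\Pi=(1,\mathbf u,b_0)$. Then $b_0$ continues along with $\mathbf u$, by the equation $\langle\Pi,d\Pi\rangle=0$.

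\begin{lemma}\label{frame}
Suppose there is a multivalued frame of $H^2(X)\oplus H^2(X)^*$ with constant Gram matrix, in which $d\mathbf u$ and the differentials of the frame vectors have meromorphic coefficients on $M$. Then condition (2) holds.
\end{lemma}

\begin{proof}
Make the frame symplectic by a constant change. The subgroup of $\Sp(\bV)$ preserving $a_0$ acts transitively on $\{a_0=1\}$, with stabilizer $\Sp(H^2\oplus H^{2*})$. Let $R$ be the element of this subgroup that sends $(1,0,0,0)$ to $\Pi$ and induces the frame. The entries of $R^{-1}dR$ are the given coefficients and $\langle\Pi,d\Pi\rangle=0$.
\end{proof}

Let $\epsilon_i$ be the coordinate vectors of $H^2(X)^*$. Using the frame $\pa_i\mathbf u,\epsilon_i$, we see that (2) holds on any domain in $H^2(X)$ where the third derivatives of $F^X$ are meromorphic.

\begin{definition}\label{reduction}
We say that $\Pi^Y$ is a \emph{reduction} of $\Pi^X$ if there are a continuation $(M,\Pi)$, a disc $\Delta$, a ball $B$ and a holomorphic map $\Delta\times B\to M$, which sends $\Delta^*\times B$ locally biholomorphically into $M^\circ$, with the following properties. Let $g$ be the monodromy around $\Delta^*$.
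\begin{enumerate}
\item As $\xi\in\Delta^*$ tends to $0$ with bounded argument, $\Pi$ converges locally uniformly to a map $\Pi_0:B\to\bV$.
\item There is an isotropic subspace $I\subset\im(g-1)$ such that the image of $\Pi_0$ in $\PP(I^\perp/I)$ is equivalent to a germ of $\cL^Y$.
\end{enumerate}
\end{definition}

Condition (2) makes sense because $\Pi_0$ lies in $\ker(g-1)=\im(g-1)^\perp$.

\begin{lemma}\label{criterion}
Assume (1), and let $I\subset\im(g-1)$ be isotropic of dimension $h^{1,1}(X)-h^{1,1}(Y)$. Suppose that $s_i,\hat F_i$, for $1\le i\le h^{1,1}(Y)$, are periods commuting with $I$ and $a_0$, with $\langle s_i,s_k\rangle=0$ and $\langle s_i,\hat F_k\rangle=\delta_{ik}$. Suppose that $s(\Pi_0):B\to H^2(Y)$ is a submersion, and that on $\Pi_0$ each $\hat F_i-\pa_iF^Y(s)$ is an affine function of $s$. Then (2) holds.
\end{lemma}

\begin{proof}
The period $a_0$ is $g$-invariant, so it commutes with $I$. It is not in $I$, since $a_0(\Pi_0)=1$. Add linear combinations of the $s_k$ to the $\hat F_i$ to make them commute, and complete $a_0,s_i,\hat F_i$ to symplectic coordinates on $I^\perp/I$. Since $\langle\Pi_0,d\Pi_0\rangle=0$, the image of $\Pi_0$ is the period vector of a function of $s$. This function differs from $F^Y$ by a polynomial of degree at most two.
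\end{proof}

\subsection{Conifold transitions}

Let $X\to Y_0$ contract disjoint $(-1,-1)$-curves $C_i$, and let $H$ be the pullback of an ample class on $Y_0$. Then $H^2(Y)$, with its cubic form, is the subspace $\{\omega:\omega\cdot C_i=0\text{ for all }i\}$. We use two theorems of Li-Ruan \cite{LR}, for classes with $H\cdot\beta>0$. First, $N^Y_{\beta'}=\sum_{\beta\mapsto\beta'}N^X_\beta$. Second, $N^X_\beta=N^{X^+}_\beta$, where $X^+$ is the flop of all the $C_i$. By the multiple cover formula,
\[F^X=F_1+\sum_i\mathrm{Li}_3(e^{\omega\cdot C_i}),\qquad F_1=\frac{\omega^3}6+\sum_{H\cdot\beta>0}N_\beta^Xe^{\omega\cdot\beta},\qquad F_1|_{H^2(Y)}=F^Y.\]

\begin{thm}\label{conifold}
If $F^X$ converges, then $F^Y$ converges and $\Pi^Y$ is a reduction of $\Pi^X$.
\end{thm}

\begin{proof}
Let $D$ be relatively ample. For large $\kappa$, the class $\kappa H+D$ is ample on $X$ and $\kappa H-D$ is ample on $X^+$. So the classes occurring in $F_1$ satisfy $|D\cdot\beta|\le\kappa H\cdot\beta$. Such $D$ span $H^2(X)$, hence $\|\beta\|\le C\,H\cdot\beta$. Convergence of $F^X$ then gives $|N_\beta^X|\le C_1^{H\cdot\beta}$. Thus $F_1$ converges on a small ball $M$ around $-\kappa H$, for large $\kappa$, and so $F^Y$ converges. The ball meets $\cD$, and the third derivatives of $F^X$ are meromorphic on it. Hence $M$ is a continuation.

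Consider the points $\omega=s+\xi v$, where $s\in H^2(Y)\cap M$, and $v$ varies near a general point of an affine hyperplane in a complement of $H^2(Y)$. Near $x=0$, the function $\mathrm{Li}_3(e^x)+\frac12x^2\log(-x)$ is holomorphic. So $\Pi$ has a limit as $\xi\to0$, and
\[(g-1)\pa_DF^X=-2\pi\sqrt{-1}\sum_i(D\cdot C_i)(\omega\cdot C_i),\qquad D\in H^2(X).\]
These periods span the same space $I$ as the $\omega\cdot C_i$, because $\sum_i(D\cdot C_i)^2$ is positive definite on real classes modulo $H^2(Y)$. Now apply Lemma~\ref{criterion} to the periods $\pa_DF^X$ with $D\in H^2(Y)$.
\end{proof}

\section{The local model}

\begin{definition}\label{simple}
A transition $X\searrow Y$ is \emph{simple} if the following holds. The exceptional locus is a disjoint union of smooth rational surfaces $E_j$. After base change, the smoothing has a projective semistable model with central fibre $X\cup\bigcup V_j$, where the $V_j$ are disjoint, $V_j\cap X=E_j$ and $-K_{V_j}=2E_j$. For each $j$, either
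\begin{itemize}
\item[(II)] $E_j$ is contracted to a point and is ample on $V_j$; or
\item[(III)] $E_j$ is contracted onto $\PP^1$, and this map extends to a quadric fibration $V_j\to\PP^1$ with $\rho(V_j)=2$.
\end{itemize}
\end{definition}

\begin{remark}\label{examples}
Lee-Wang-Wang \cite[Section 1]{LWW} prove that every primitive Type II transition has a model of type (II) after a symplectic deformation. We use the model only through the degeneration formula, which holds for symplectic sums \cite{LR}. So everything below applies to these transitions.

For examples of (III), let $E$ be a smooth conic bundle over $\PP^1$. Along the singular curve, the smoothing has equations $q(x_1,x_2,x_3)=t\vartheta+\cdots$, where $\vartheta$ is a section of a line bundle on $\PP^1$. Suppose that $\vartheta$ has only simple zeros, away from the singular fibres of $E$. Setting $t=\tau^2$ and blowing up the curve gives a simple model, with $V=\{q=\vartheta\tau^2\}$.
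\end{remark}

\subsection{The potentials}

In this section we fix one pair $i:E\hookrightarrow V$.

\begin{notation}
Put $K=K_E$, $c=-K$ and $d=c^2$. In case (III), let $f$ be the fibre class of $E$ and $\delta$ its number of singular fibres. In case (II), put $f=0$. Let $L\subset H^2(E)$ be the image of $H^2(V)$. Let $\pi:P=\PP(K\oplus\cO)\to E$ have sections $E_0$ and $E_\infty$, with normal classes $K$ and $c$.
\end{notation}

The restriction $H^2(V)\to L$ is an isomorphism, $L$ contains an ample class, and $L\neq H^2(E)$. In case (II) the last statement follows from the classification: $\rho(V)=1$ for $d\le5$ and $d=8$, $\rho(V)=2$ for $d=7$, and $\rho(V)\in\{2,3\}$ for $d=6$. In case (III), comparing discriminants shows that $V$ has $2\delta-4$ singular fibres, so $\delta\ge3$. Thus $L^\perp=\ker i_*$ is nonzero and negative definite.

Define
\begin{align*}
\Phi(s,p)&=\sum_{\beta\ne0,\,k}\langle\pt^k\rangle^E_\beta\, e^{s\cdot\beta}\frac{p^k}{k!},&&s\in H^2(E),\\
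F_V(s,p)&=\frac16\int_Vs^3+\sum_{\beta\ne0,\,k}\langle\pt^k\rangle^V_\beta\, e^{s\cdot\beta}\frac{p^k}{k!},&&s\in L,\\
F_P(t,s,p)&=\frac{ts^2}2+\frac{t^2\,s\cdot K}2+\frac{t^3d}6+\sum_{\beta\ne0,\,k}\langle\pt^k\rangle^P_\beta\, e^{(s+tE_0)\cdot\beta}\frac{p^k}{k!},&&s\in H^2(E).
\end{align*}
In these sums $k=c\cdot\beta-1$, $k=E\cdot\beta$ and $k=E_\infty\cdot\beta$, respectively. We abbreviate $F=F_V$. Subscripts on $F$ and $\Phi$ denote derivatives.

Let $*$ be the big quantum product of $E$ at $w\one+s+p\,\pt$, and let $(\,,\,)$ be the Poincar\'e pairing. We identify classes with vector fields, so that $\pa_\one=\pa_w$ and $\pa_\pt=\pa_p$. The Euler field and the grading operator are
\[\cE=w\one+c-p\,\pt,\qquad\mu|_{H^{2k}(E)}=k-1.\]

The potential of a rational surface converges on a nonempty open set \cite[Appendix A]{GS}. So the coefficients of $\Phi$ grow at most exponentially in the degree for an ample class $c+mf$. Write $s=s'+f\log y$. It follows that $\Phi$ is holomorphic in $(s',y,p)$ near zero. We call this point \emph{the origin}. We write $\cU$ for the set of $(s,p)$ with $(s',y,p)$ sufficiently small.

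By \cite[Section 4]{GP}, the surface $E$ deforms to one with the following property. A nonconstant genus zero stable map through $n\ge0$ very general points has $c\cdot\beta\ge n+1$. In the case of equality there are finitely many such maps in each class, and their domains are irreducible. When computing invariants of $P$ or $(P,E_0)$, we may assume that $E$ has this property.

\begin{lemma}\label{curves}
Consider a connected nonconstant genus zero map of class $\beta$ through $n$ very general points of $E_\infty$.
\begin{enumerate}
\item If it is a stable map to $P$ with $E_\infty\cdot\beta=n$, then it consists of the fibres through these points and possibly a curve in $E_0$.
\item If it is a relative map to $(P,E_0)$ with $\pi_*\beta\neq0$, then $E_\infty\cdot\beta\ge E_0\cdot\beta+n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $E_\infty=E_0+\pi^*c$, which gives (2). For (1), take a component that lies neither in a fibre nor in $E_0$. By the same identity, its $E_\infty$-degree exceeds the number of given points on it. For every other component, the degree is at least the number of points.
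\end{proof}

Write $\corr{\cdots}=\sum\langle\cdots,\pt^n\rangle^V_\beta e^{s\cdot\beta}p^n/n!$.

\begin{prop}\label{cap}
The invariants in $F_V$ and $F_P$ equal the relative invariants of $(V,E)$ and $(P,E_\infty)$ with $k$ simple contacts at given points. Moreover, for $s\in L$ and $a,b\in H^2(E)$,
\begin{equation}\label{two}
\corr{i_*a,i_*b}=(a\cdot b)F_p+\Phi_{ab},\qquad\corr{\psi\,i_*b}=(K\cdot b)F_p+\Phi_b.
\end{equation}
\end{prop}

\begin{proof}
Degenerate $V$ to $V\cup_{E=E_0}P$, put all insertions on $E_\infty$, and apply the degeneration formula \cite{LR,Li}. Define the \emph{excess} of a connected component on the $P$ side to be its $E_\infty$-degree minus its number of point insertions. By Lemma~\ref{curves}(2), the excess is nonnegative. It vanishes only for a fibre through one of the points. For $\langle\pt^k\rangle$ the total excess is zero, which proves the first statement for $V$. The proof for $P$ is the same.

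For \eqref{two}, we may represent $a$ and $b$ by general very ample curves. In the second identity we compute the equivalent insertion $(\psi+E)\,i_*b$; the class $\psi+E$ imposes tangency to $E_\infty$. With $n$ point insertions, the total excess is one. So a single component, of excess one, carries the remaining insertions. There are two cases.

If this component is a fibre, it contributes $(a\cdot b)F_p$ to the first correlator. It contributes zero to the second, because it is not tangent to $E_\infty$.

Otherwise it has no contact with $E_0$, so it is the whole curve. It projects to one of the finitely many curves in $E$ with $c\cdot\beta=n+1$ through the $n$ points. Its lifts to $P\setminus E_0$ are the sections of $\cO_{\PP^1}(n+1)$. In either correlator the insertions impose $n+2$ independent linear conditions, which leave only the zero section. A lift to an expanded target meets $E_\infty$ properly, in a scheme of length $n+1$, and cannot satisfy them. Counting the positions of the markings gives $\Phi_{ab}$ and $\Phi_b$. Finally, $E\cdot i_*b=-(K\cdot b)\pt$.
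\end{proof}

\subsection{The periods of $P$}

By Lemma~\ref{curves}(1), $F_P$ is the sum of its cubic terms, $pe^t$, and a series $G$. The monomials of $G$ are $e^{(s+tK)\cdot\beta}(pe^t)^k$, with $\beta\in H_2(E)$ and $k<c\cdot\beta$. So $w=\pa_pF_P=e^t+O(e^{-t})$ can replace $t$ as a coordinate. Regard
\[t,\qquad t_D=\pa_tF_P,\qquad\varpi_b=\pa_bF_P\quad(b\in H^2(E))\]
as functions of $(w,s,p)$. Write $\nabla^2$ for the Hessian in these coordinates.

\begin{thm}\label{periods}
Each of these functions $\varpi$ satisfies
\begin{equation}\label{pde}
\nabla^2\varpi(v,v')=\nabla^2\varpi(\one,v*v'),
\end{equation}
and $\cE t=1$, $\cE t_D=0$, $\cE\varpi_b=b\cdot s$. They converge for $(s,p)\in\cU$ and large $|w|$, uniformly up to $y=0$ apart from the terms polynomial in $s$. They continue analytically to the complement of $\det(\cE*)=0$.
\end{thm}

\begin{proof}
Let $\CC^*$ act on $P$ with weight $\lambda$ normal to $E_0$, and put the points on $E_\infty$. In the localization formula, only the curves of Lemma~\ref{curves}(1) contribute. Each fibre gives an edge factor $-\lambda^{-2}$, a factor $-\lambda$ from the insertion, and a node factor $\lambda/(\lambda-\psi)$. Hence
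\[G=\sum_{\beta\neq0,\,k}\frac{e^{(s+tK)\cdot\beta}}{k!}\langle\mathbf t(\psi)^k\rangle^{\mathrm{tw}}_\beta,\qquad\mathbf t(\psi)=\frac{pe^t\,\pt}{\lambda-\psi},\]
where the theory of $E$ is twisted by the inverse equivariant Euler class of $K$.

Write the $J$-function of $E$ at $s+p\,\pt$ as $J=e^{s/z}\sum_mJ_m$, where $J_m$ collects the terms $e^{s\cdot\beta}p^k$ with $k-c\cdot\beta=m$. Then $J_m$ is homogeneous of degree $m+1$. We have $J_1=p\,\pt$, $J_0=z$, and $J_m=0$ for $m>1$. For the moment let $w$ be a new variable, and put
\[\mathcal I=e^{s/z}\sum_mJ_m\,(z\pa_w)^{-m}w^{(\lambda+K)/z}.\]
This is the usual hypergeometric modification of $J$, with $K\cdot\beta$ replaced by $m$, followed by a rescaling of the parameters and a shift along $\one$. It lies on the twisted Lagrangian cone, after $z\mapsto-z$ and expansion in $\lambda^{-1}$, by the quantum Riemann-Roch argument of \cite{CG} and \cite[Section 4]{CCIT}. That argument is written for the vector field $\pa=\pa_K$. It uses only that $z\pa$ preserves the tangent spaces to the cone, and acts on the summands of $J$ as $K+mz$. Here both statements hold for $\pa=\pa_K+p\pa_p$.

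For $m<0$, the $m$-th term is divisible by $\lambda+K$. So by homogeneity
\[\mathcal I=e^{s/z}w^{(\lambda+K)/z}\Bigl(z+\frac{pw\,\pt}{\lambda+z}+(\lambda+K)\bigl(t_1+O(z^{-1})\bigr)\Bigr),\]
for a scalar series $t_1$. Put $t=\log w+t_1$. The part of $e^{-(s+t(\lambda+K))/z}\mathcal I$ that is regular at $z=0$ is $z+\mathbf t(-z)$, as one sees from the residue at $z=-\lambda$. This determines the point of the cone. The string and divisor equations and homogeneity now give
\begin{equation}\label{cone}
e^{-(s+t(\lambda+K))/z}\mathcal I=z+\frac{pe^t\,\pt}{\lambda+z}+\frac{p\pa_pG\,\pt}{z}+(\lambda+K)\Bigl(\frac{\operatorname{grad}_sG}{z}+O(\lambda)+O(z^{-2})\pt\Bigr).
\end{equation}
Work modulo $\pt$, and let $\Psi$ be the limit of $(\mathcal I-ze^{s/z})/(\lambda+K)$ as $\lambda\to0$. By \eqref{cone},
\[\Psi=t+z^{-1}\operatorname{grad}_sF_P.\]
From its definition, $\mathcal I|_{\lambda=0}=ze^{s/z}+pw\,\pt/z+K\Psi$. Comparing the coefficient of $\pt/z$ with \eqref{cone} gives $w=e^t+\pa_pG$. So the new variable is indeed $w=\pa_pF_P$.

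Now apply the transformation $J\mapsto\mathcal I$ to the equation $z\pa_v\pa_{v'}J=\pa_{v*v'}J$, where $\pa_\one J=J/z$. Write $|v|=k$ for $v\in H^{2k}(E)$. The transform of $\pa_uJ$ is $(z\pa_w)^{|u|-1}\pa_u\mathcal I$. The coefficient of $u$ in $v*v'$ has $m=|u|-|v|-|v'|$. Cancelling a power of $z\pa_w$ shows that $\mathcal I$ satisfies \eqref{pde}. Hence so do $\Psi$, $t$ and $\varpi_b$. So does
\[t_D=\varpi_K+\tfrac12s^2+pw,\]
because the Hessian of $\frac12s^2+pw$ is the Poincar\'e pairing. The Euler equations hold because $\cE$ kills the monomials of $t_1$ and $G$.

The derivative of $\cE$ in the direction $u$ is $-\mu u$. So \eqref{pde} implies
\begin{equation}\label{master}
\nabla^2\varpi(\one,\cE*u)=\pa_u(\cE\varpi)+\pa_{\mu u}\varpi.
\end{equation}
Together, \eqref{pde} and \eqref{master} form a linear system for $d\varpi$, with poles on $\det(\cE*)=0$ and a Fuchsian singularity at $w=\infty$. The coefficients of our series in $w^{-1}$ are holomorphic, because those of $J$ are. Formal solutions at a Fuchsian singularity converge, which proves the last assertions.
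\end{proof}

Differentiating $dF_P=t_D\,dt+\pa_sF_P\cdot ds+w\,dp$ gives
\begin{equation}\label{form}
dt_D\wedge dt+d(\pa_sF_P)\wedge ds=dp\wedge dw.
\end{equation}
In particular, $(t,t_D)$ has nonzero Jacobian with respect to $(w,p)$. A solution of \eqref{pde} with $\cE\varpi$ constant is determined by its value and gradient at one point. It is therefore a linear combination of $1$, $t$, $t_D$ and the coordinates of $s$. This applies to the difference of any two branches of one of our functions.

\subsection{The transition locus}

For $s\in L$, put
\[x=w-F_p,\qquad\cE_0=\cE-x\one,\qquad\tilde p=\pt+F_{pp}\one,\qquad\tilde a=a+F_{pa}\one\quad(a\in L).\]
Thus $\one,\tilde a,\tilde p$ are the coordinate vector fields of $(x,s,p)$. Let $H_L=\CC\one\oplus L\oplus\CC\pt$. Let $\chi$ be the linear function on $H_L$ with $\chi(\one)=1$ and $\chi(\tilde a)=\chi(\tilde p)=0$.

\begin{thm}\label{locus}
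Let $s\in L$.
\begin{enumerate}
\item For $v\in H_L$ and $\alpha\in L^\perp$ we have $v*\alpha=\chi(v)\alpha$. Hence $H_L$ is a subalgebra and $\chi$ is a character of it. Moreover $\chi(\cE)=x$.
\item Given $a,b\in L$, define $u_1\in L$ by $u_1\cdot a'=F_{aba'}$ for all $a'\in L$, and put $u=F_{pab}\one+u_1$. Then $\tilde a*\tilde b=\cE_0*u$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $i_*\alpha=0$, the identities \eqref{two} give $\Phi_{\alpha b}=-(\alpha\cdot b)F_p$ and $\Phi_\alpha=0$. Differentiating along $L$ and $p$ gives $v*\alpha=\chi(v)\alpha$. The orthogonal complement $H_L$ of $L^\perp$ is then a subalgebra. The divisor equation reads $F_c=\frac12s^2+pF_p$, so $\chi(\cE)=w-F_{pc}+pF_{pp}=x$.

The quantum product of $a$ and $b$ on $V$ is $F_{pab}\one+i_*u_1$. For $b'\in H^2(E)$, topological recursion gives $\corr{a,b,\psi\,i_*b'}=\corr{i_*u_1,i_*b'}$. By the divisor equation and \eqref{two}, this says
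\[\Phi_{abb'}+(a\cdot b')F_{pb}+(b\cdot b')F_{pa}=(c\cdot b')F_{pab}+(u_1\cdot b')F_p+\Phi_{u_1b'}.\]
Since $(\pa_c-p\pa_p)\Phi=\Phi$, this is the equation $(\tilde a*\tilde b,b')=(\cE_0*u,b')$. Also $(\cE_0*u,\one)=F_{abc}-pF_{pab}=a\cdot b=(\tilde a*\tilde b,\one)$. So the two sides of (2) differ by a multiple of $\one$. Both are killed by $\chi$, hence they agree.
\end{proof}

In particular $F_p=-\Phi_{\alpha\alpha}/\alpha^2$ is holomorphic near the origin.

\subsection{Analytic continuation to the transition locus}

Let $\varpi$ solve \eqref{pde} with $\cE\varpi=(a+\alpha)\cdot s+\text{const}$, where $a\in L$ and $\alpha\in L^\perp$. For $s\in L$, put
\[\theta_0=\pa_w\varpi,\qquad\theta_1=\pa_{\tilde p}\varpi-F_{pa},\qquad r(v,v')=(\cE^{-1}*v,v').\]
For $u\in H_L$ and $\alpha'\in L^\perp$, equation \eqref{master} becomes
\begin{equation}\label{restricted}
\nabla^2\varpi(\one,\cE*u)=(u,\tilde a)+(u,\one)\theta_1-(u,\tilde p)\theta_0,\qquad x\,\pa_x\pa_{\alpha'}\varpi=\alpha'\cdot\alpha.
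\end{equation}
In particular, for fixed $(s,p)$,
\begin{equation}\label{system}
\begin{aligned}
\pa_x\theta_0&=-r(\one,\tilde p)\theta_0+r(\one,\one)\theta_1+r(\one,\tilde a),\\
\pa_x\theta_1&=-r(\tilde p,\tilde p)\theta_0+r(\one,\tilde p)\theta_1+r(\tilde p,\tilde a).
\end{aligned}
\end{equation}
By \eqref{form}, the functions $t$ and $t_D$ give a basis of solutions of the homogeneous system.

Let $A$ be the generalized kernel of $\cE_0*$ on $H_L$. It is a direct factor of $H_L$, and it is nonzero because $\chi(\cE_0)=0$. Two cases will occur.
\begin{itemize}
\item[(a)] $\dim A=1$. Then $r(\one,\one)$ has a simple pole with nonzero residue at $x=0$, and $r(\,\cdot\,,v)$ is holomorphic for $v\in\ker\chi$.
\item[(b)] $A$ is local of dimension two. Its maximal ideal has square zero. So for $v,v'\in\ker\chi$, the functions $r(\one,\one)$, $r(\one,v)$ and $r(v,v')$ have poles of order at most $2$, $1$ and $0$. Hence $\Theta=(x\theta_0,\theta_1)$ solves a system $x\pa_x\Theta=\mathsf M(x)\Theta+O(x)$, with $\mathsf M$ holomorphic and $\operatorname{tr}\mathsf M(0)=1$.
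\end{itemize}

\begin{lemma}\label{exponents}
At every point near the origin with $s\in L$, either (a) holds, or (b) holds and the eigenvalues of $\mathsf M(0)$ have real parts in $(0,1)$. Moreover, $F$ minus its cubic term is holomorphic near the origin.
\end{lemma}

\begin{proof}
We first work at the origin, where $\cE_0=F_p\one+c$. We use the known small quantum cohomology of del Pezzo surfaces \cite{CM,Gi}.

For $d=8,7,6$, the characteristic polynomial of $c*$ on $H^*(E)$ is
\[T^2(T^2-16),\qquad(T+1)^2(T^3+T^2-18T-43),\qquad(T-6)(T+2)^3(T+3)^2.\]
The eigenvalue $-F_p$ has multiplicity $\dim A+\dim L^\perp$. This forces $\dim A=1$; for $V=(\PP^1)^3$ we use that $F_p=3$. For $d=5$, the polynomial on $H_L$ is $(T+3)(T^2-5T-25)$, so again $\dim A=1$.

For $d=1,2,3,4$, let
\[(m,\kappa,e)=(60,432,\tfrac16),\quad(12,64,\tfrac14),\quad(6,27,\tfrac13),\quad(4,16,\tfrac12).\]
The algebra $H_L$ is generated by $c$, with the relation $(c+m)^3=\kappa(c+m)^2$. If (a) fails, then (b) holds, $x=w-m$, and $r(\one,\one)=d/(x^2(x+\kappa))$. The hypergeometric formula for $J$ gives
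\[\pa_wt=x^{-1}\,{}_2F_1(e,1-e;1;-\kappa/x);\]
compare \cite{LWW}. This hypergeometric equation is irreducible, so the branches of $\pa_wt$ span the functions $\theta_0$ of all homogeneous solutions. Hence $x\theta_0=O(|x|^e|\log x|)$. The first equation in \eqref{system} gives the same bound for $\theta_1$. So both eigenvalues of $\mathsf M(0)$ have positive real part, and their sum is $1$.

In case (III), only the fibre class and the $2\delta$ components of singular fibres contribute at the origin. They give
\[f*f=0,\qquad f*c=2\pt,\qquad c*c=4\one+\delta f+d\,\pt.\]
So $H_L$ has two local factors of dimension two, on which $c*$ has eigenvalues $\pm2$. Also $\tilde p=\pt$, $r(\tilde p,\tilde p)=0$ and $r(\one,\tilde p)=w/(w^2-4)$. Hence both eigenvalues of $\mathsf M(0)$ are $\frac12$.

Now take a nearby point at which (a) fails. Then $\dim A=2$, and $A$ is a small deformation of the factor at the origin. If $A$ is local, the claim follows by continuity.

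Otherwise $A$ has two idempotents $\varepsilon_1,\varepsilon_2$, which extend to nearby points. Write $\cE*\varepsilon_i=x_i\varepsilon_i$. Differentiate the first equation along $\varepsilon_1$, using $\pa_v(\cE*)=v*{}+[v*,\mu]$, and pair with $\varepsilon_2$. This gives
\[(\mu\varepsilon_1,\varepsilon_2)=(x_2-x_1)(\pa_{\varepsilon_1}\varepsilon_1,\varepsilon_2),\]
which vanishes at our point. Since $\mu$ is skew, its projection to $A$ is zero. So the homogeneous system \eqref{master} on $H_L$ has a simple pole with nilpotent residue, and its monodromy is unipotent. This is impossible, because the monodromy around a fixed small circle is close to the one at the origin, which is not unipotent.

It remains to treat the terms of $F$ that do not involve $p$. They occur only in case (III), and only $F_{fff}$ is in question. In Theorem~\ref{locus}(2) with $a=b=f$, it appears as the coefficient of $\cE_0*f^\vee$, where $f^\vee=\frac12c-\frac d4f$. This vector is nonzero at the origin, and all other terms are holomorphic.
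\end{proof}

We also use the Cauchy-Kovalevskaya estimate. Equation \eqref{pde} expresses every derivative of $d\varpi$ through $\pa_wd\varpi$, with bounded coefficients independent of $w$. So there is a constant $\eta>0$ with the following property. Write $\sigma=(s,p)$. Suppose that at $\sigma_0$ the gradient $d\varpi$ is holomorphic and bounded by $C$ on a $w$-disc of radius $\rho\le1$. Then it is holomorphic and bounded by $2C$ on the disc of half the radius, for $|\sigma-\sigma_0|\le2\eta\rho$. The same holds within $\{s\in L\}$, since $H_L$ is a subalgebra.

\begin{prop}\label{limit}
Fix $\sigma_0\in\cU$ with $s\in L$, and put $w_0=F_p(\sigma_0)$. Choose branches near $w_0$, and let $g$ be the monodromy around $w_0$.
\begin{enumerate}
\item For some $\varepsilon>0$, the gradients of $t$, $t_D$ and $\varpi_b$ are $O(|w-w_0|^{\varepsilon-1})$ on the cone $|\sigma-\sigma_0|\le\eta|w-w_0|$, for bounded $\arg(w-w_0)$.
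\item There is $t'\in(g-1)(\CC t+\CC t_D)$ with $\pa_wt'\ne0$.
\item For $b=a+\alpha$ there is $\hat\varpi_b\in\varpi_b+\CC t+\CC t_D$ with $(g-1)\hat\varpi_b=2\pi\sqrt{-1}\,\alpha\cdot s$. Its restriction to $\{s\in L\}$ is holomorphic near $(w_0,\sigma_0)$. On $\{x=0\}$, the difference $\hat\varpi_b-F_a$ is an affine function of $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Work first at $\sigma_0$. In case (a), the system \eqref{system} has a simple pole with nonzero nilpotent residue. So $\theta_0=O(|\log x|)$ and $\theta_1$ is bounded. In case (b), we have $\Theta=O(|x|^\varepsilon)$ by Lemma~\ref{exponents}. Equations \eqref{restricted} bound the other components of the gradient, and the Cauchy-Kovalevskaya estimate gives (1). In both cases the homogeneous system has nontrivial monodromy, which gives (2).

In both cases \eqref{system} also has a holomorphic solution with $\theta_1(0)=0$. In case (b), this is because $\mathsf M(0)$ has no integer eigenvalue and the inhomogeneous term vanishes at $x=0$. Choose $\hat\varpi=\hat\varpi_b$ to give this solution. By \eqref{restricted}, its gradient along $H_L$ is holomorphic at $x=0$. By the Cauchy-Kovalevskaya estimate, $\hat\varpi$ is holomorphic on $\{s\in L\}$ near $(w_0,\sigma_0)$.

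Now $(g-1)\hat\varpi$ is a combination of $1,s,t,t_D$ that vanishes on $\{s\in L\}$. So it is a linear function of $s$ vanishing on $L$. The second equation in \eqref{restricted} identifies it.

It remains to restrict to $x=0$. Let $u\in H_L$ be the class with $(u,\,\cdot\,)=\chi$. Then $\cE*u=xu$, so \eqref{restricted} gives $\theta_1=x\nabla^2\hat\varpi(\one,u)$. Thus $\hat\varpi-F_a$ is independent of $p$ on $\{x=0\}$. Next let $a',a''\in L$, and write $\tilde a'*\tilde a''=\cE_0*u$ as in Theorem~\ref{locus}(2). On $\{x=0\}$, equations \eqref{pde} and \eqref{master} give
\[\pa_{\tilde a'}\pa_{\tilde a''}\hat\varpi=\nabla^2\hat\varpi(\one,\cE*u)+F_{pa'a''}\theta_0=(u,a)+\pa_{\mu u}\hat\varpi+F_{pa'a''}\theta_0=F_{aa'a''},\]
because $\mu u=-F_{pa'a''}\one$. This proves (3).
\end{proof}

\section{The global case}

Let $X\searrow Y$ be simple, or primitive of Type II as in Remark~\ref{examples}. We add an index $j$ to the objects attached to $E_j$.

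\subsection{The degeneration formula}

Let $H$ be the class induced by a polarization of the smoothing. Choose a rational complement $H'\ni H$ of $\bigoplus\CC E_j$ in $H^2(X)$. By Mayer-Vietoris,
\[H^2(Y)=\{\omega\in H':\ \omega|_{E_j}\in L_j\text{ for all }j\}.\]
The cubic form of $Y$ is the sum of those of $X$ and the $V_j$.

A relative map to $(X,\bigcup E_j)$ with $\ell$ contact points has virtual dimension $\ell-\sum E_j\cdot\beta$. So only simple, unconstrained contacts contribute. Let $n_\beta$ be the resulting invariants, with unordered contacts, and put
\[F_0(w,\omega)=\frac{\omega^3}6+\sum_{\beta\neq0}n_\beta\,e^{\omega\cdot\beta}\prod_jw_j^{E_j\cdot\beta},\qquad\omega\in H'.\]
Write $\omega=\omega'+H\log y$. The class $\kappa H-\sum E_j$ is ample for large $\kappa$, and all $E_j\cdot\beta$ in this sum are nonnegative. So the sum is a power series in $y$ without constant term, and its coefficients are \emph{polynomials} in $w$.

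\begin{lemma}\label{trees}
As formal series in $y$,
\begin{align*}
F^X\Bigl(\omega+\sum t_jE_j\Bigr)&=\operatorname*{crit}_{w,p}\Bigl[F_0(w,\omega)+\sum_j\bigl(F_{P_j}(t_j,\omega|_{E_j},p_j)-p_jw_j\bigr)\Bigr],\\
F^Y(\omega)&=\operatorname*{crit}_{w,p}\Bigl[F_0(w,\omega)+\sum_j\bigl(F_{V_j}(\omega|_{E_j},p_j)-p_jw_j\bigr)\Bigr],
\end{align*}
where $\operatorname{crit}$ is the value at the unique formal critical point.
\end{lemma}

\begin{proof}
Apply the degeneration formula to $X\rightsquigarrow X\cup\bigcup P_j$ and $Y\rightsquigarrow X\cup\bigcup V_j$. In genus zero it is a sum over bipartite trees. Each edge has contact order one, and carries $\one$ on the $X$ side and $\pt$ on the other. By Proposition~\ref{cap}, the vertex weights are the coefficients of $F_0$ and of $F_{P_j}$ or $F_{V_j}$. This sum over trees is the standard expansion of the critical value.
\end{proof}

\begin{lemma}\label{converge}
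Suppose that $F^X$ converges. For every large $R_0$, the function $F_0-\omega^3/6$ is holomorphic near $\{|w_j|\le R_0,\ \omega'=0,\ y=0\}$. Moreover $F^Y$ converges.
\end{lemma}

\begin{proof}
At the first critical point in Lemma~\ref{trees},
\[\pa_{t_j}F^X=\pa_tF_{P_j},\qquad w_j=\pa_pF_{P_j},\qquad p_j=\pa_{w_j}F_0.\]
Take $\operatorname{Re}t_j$ near $\log R_0$, and then $y$ small. Both $F^X$ and $F_{P_j}$ converge there. We have $\pa_p\pa_tF_{P_j}\neq0$, and $p=0$ when $y=0$. So the first equation determines $p$ as a holomorphic function of $(t,\omega',y)$. The second can then be solved for $e^{t_j}$ in terms of $w$. Hence
\[F_0=F^X+\sum_j(p_jw_j-F_{P_j})\]
converges near the torus $|w_j|=R_0$. Its coefficients in $y$ are polynomials in $w$. By the maximum principle, it converges on the polydisc.

By Lemma~\ref{exponents} and the implicit function theorem, the second critical value, minus its cubic term, is holomorphic in $(\omega',y)$ near zero. Its $y^n$-coefficient is a Laurent polynomial of degree $O(n)$ in $e^{\omega'}$, bounded by $C^n$ on a fixed ball. So the individual invariants $N^Y_\beta$ grow at most exponentially.
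\end{proof}

\subsection{Analytic continuation of the period vector}

Let $M$ be the product of a polydisc in $w$, of radius slightly larger than $R_0$, and a small ball around $-\kappa H$ in $H'$. Here $\kappa$ is large. On $M$ put $p_j=\pa_{w_j}F_0$. The $p_j$ and their derivatives are as small as we like. By Lemma~\ref{trees}, the middle components of $\Pi^X$ are
\begin{equation}\label{components}
\omega,\qquad t_j,\qquad\pa_{t_j}F^X=t_{D,j},\qquad\pa_bF^X=\pa_bF_0+\sum_j\varpi_{b|_{E_j}}\quad(b\in H').
\end{equation}
The local functions are evaluated at $(w_j,\omega|_{E_j},p_j)$. By Theorem~\ref{periods}, they continue to the complement $M^\circ$ of the discriminants.

\begin{lemma}\label{iscont}
This is a continuation of $\Pi^X$.
\end{lemma}

\begin{proof}
Let $\mathbf v(w,p,\omega)$ be the vector \eqref{components} with the terms $\pa_bF_0$ omitted and the $p_j$ regarded as independent. Let $b_i$ be a basis of $H'$. Consider the vectors
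\[\pa_{w_j}\mathbf v,\qquad\pa_{p_j}\mathbf v,\qquad\pa_{b_i}\mathbf v,\qquad\epsilon_i,\]
where $\epsilon_i$ is the coordinate vector of the component $\pa_{b_i}F^X$. By \eqref{form}, their Gram matrix is constant and invertible. By \eqref{pde} and \eqref{master}, each second derivative of $\mathbf v$ is a sum over $j$ of vectors
\[\pa_{\mu u}\mathbf v+\sum_i(u,b_i|_{E_j})\,\epsilon_i,\]
where $u\in H^*(E_j)$ is meromorphic and $\mu u$ is a combination of $\pa_{w_j}$ and $\pa_{p_j}$. Finally, $\mathbf u=\mathbf v+\sum\pa_{b_i}F_0\,\epsilon_i$. So Lemma~\ref{frame} applies.
\end{proof}

\begin{thm}\label{global}
If $F^X$ converges, then $F^Y$ converges and $\Pi^Y$ is a reduction of $\Pi^X$.
\end{thm}

\begin{proof}
For $s\in H^2(Y)$ near $-\kappa H$, let $(w^Y(s),p^Y(s))$ be the second critical point in Lemma~\ref{trees}. It satisfies $w_j=\pa_pF_{V_j}$. So it lies on the transition locus of every local model. Consider the points
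\[w=w^Y(s)+\xi v,\qquad\omega=s+\xi m\]
of $M$. Here $v$ is near $(1,\dots,1)$ with $v_1=1$, and $m$ is small in a complement of $H^2(Y)$ in $H'$. Let $B$ be a small ball of general parameters $(s,v,m)$. For small $\xi\ne0$, this map is a local biholomorphism into $M^\circ$.

Since $m$ and the derivatives of the $p_j$ are small, each of these arcs stays in the cones of Proposition~\ref{limit}(1). So the components \eqref{components} converge as $\xi\to0$, with integrable derivatives. Their limits do not depend on $v$ or $m$. The last component converges by the Legendrian condition. By Osgood's theorem on pointwise limits of holomorphic functions, the convergence is uniform after shrinking $B$. The monodromy $g$ around $\xi=0$ acts on each local model as in Proposition~\ref{limit}.

For $b\in H'$, write $b|_{E_j}=a_j+\alpha_j$ with $a_j\in L_j$ and $\alpha_j\in L_j^\perp$. Put
\[\hat F_b=\pa_bF_0+\sum_j\hat\varpi_{b|_{E_j}}.\]
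This is a period of $X$, since it differs from $\pa_bF^X$ by a combination of the $t_j$ and $t_{D,j}$. By Proposition~\ref{limit}(3),
\[(g-1)\hat F_b=2\pi\sqrt{-1}\sum_j\alpha_j\cdot\omega|_{E_j}.\]
The spaces $L_j^\perp$ are negative definite. So these periods span all linear functions on $H'$ that vanish on $H^2(Y)$.

Let $I$ be spanned by these functions and the periods $t'_j$ of Proposition~\ref{limit}(2). Each $t_j'$ is a combination of $1,\omega,t_j,t_{D,j}$, and involves $t_j$ or $t_{D,j}$. Hence $I\subset\im(g-1)$ is isotropic, of dimension $h^{1,1}(X)-h^{1,1}(Y)$.

For $b\in H^2(Y)$, the period $\hat F_b$ is $g$-invariant, so it commutes with $I$. By Proposition~\ref{limit}(3), its limit is
\[\pa_bF_0+\sum_j\pa_bF_{V_j}=\pa_bF^Y,\]
up to an affine function of $s$. Lemma~\ref{criterion} finishes the proof.
\end{proof}

\section{Connection to mirror families}

Let $\mathcal Z\to S$ be a smooth projective family over a smooth irreducible quasi-projective variety. Suppose that its fibres are birational to Calabi-Yau 3-folds. Let $\VV$ be the smallest complex local subsystem of the third cohomology that contains the lines $H^{3,0}$. These lines define a multivalued period map from $S$ to $\PP(\VV)$.

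\begin{definition}\label{mirror}
The family is a \emph{mirror family} of $X$ if $F^X$ converges, $\dim S=h^{1,1}(X)$, the cup product is nondegenerate on $\VV$, and some germ of the period map is an embedding onto a Legendrian germ equivalent to a germ of $\cL^X$.
\end{definition}

In other words, the Yukawa coupling in suitable flat coordinates is $\pa^3F^X$. The Hodge filtration on $\VV$ is generated by the derivatives of $H^{3,0}$. So $\VV$ is then locally isomorphic to the quantum connection of $X$, with its filtration and pairing. We identify its fibre with $\bV$. We may always replace $S$ by a finite cover of a dense open subset.

\subsection{Extension of the mirror map}

\begin{lemma}\label{quadrics}
Suppose that $X$ has a mirror family and that some $N_\beta^X$ is nonzero. Then no nonzero element of $\mathfrak{sp}(\bV)$ is tangent to $\cL^X$.
\end{lemma}

\begin{proof}
The third cohomology is a direct sum of irreducible complex variations of Hodge structure \cite{De}, and the line $H^{3,0}$ lies in one of them. The same holds on any finite cover, and $\VV$ is spanned by the Hodge lines near one point. So the Lie algebra $\mathfrak g$ of the algebraic monodromy group acts irreducibly on $\bV$, and is semisimple. The traceless Hodge grading operator $h$ at any point normalizes $\mathfrak g$ \cite{An}. By Schur's lemma, $h\in\mathfrak g$.

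Let $\mathfrak a$ be the Lie algebra of elements tangent to $\cL^X$. Tangency persists under analytic continuation, so $\mathfrak g$ normalizes $\mathfrak a$. The algebra $\mathfrak g+\mathfrak a$ acts irreducibly. It is therefore semisimple, and splits as $\mathfrak a\oplus\mathfrak b$. Suppose that $\mathfrak a\ne0$. We claim that $\cL^X$ is open in an algebraic variety.

Each Hodge line is the top eigenspace of an element $h\in\mathfrak a\oplus\mathfrak b$. If $\mathfrak b=0$, it is a highest weight line for $\mathfrak a$. So $\cL^X$ lies in the closed orbit, and is open in it because $\mathfrak a$ is tangent to $\cL^X$.

If $\mathfrak b\ne0$, then $\bV$ is the tensor product of a symplectic space of dimension $n_1\ge2$ and an orthogonal space of dimension $n_2\ge3$. Each Hodge line is a decomposable tensor whose second factor is isotropic. Hence
\[\tfrac12n_1n_2-1=\dim\cL^X\le(n_1-1)+(n_2-2).\]
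This says $(n_1-2)(n_2-2)\le0$. So $n_1=2$, equality holds, and $\cL^X$ is open in the product of $\PP^1$ and a quadric.

By the claim, $\pa F^X$ is an algebraic function of $\omega$. Its instanton part is then algebraic and periodic, hence constant. So all $N_\beta^X$ vanish, a contradiction.
\end{proof}

\begin{lemma}\label{extension}
Under the same hypotheses, let $(M,\Pi)$ be a continuation of $\Pi^X$. After changing $S$, we may assume that the local monodromies are unipotent, and that there are a finite \'etale Galois cover $S\to T$ and a dominant meromorphic map $\nu:M\dashrightarrow T$ with the following property. Outside a proper analytic subset of $M$, the map $\nu$ has local lifts to $S$ that identify $[\Pi]$ with the period map.
\end{lemma}

\begin{proof}
Let $\mathcal J^k$ be the variety of $k$-jets of submanifolds of $\PP(\bV)$ of dimension $\dim S$. The Gauss-Manin connection on $\VV$ and the Hodge line are algebraic. So an algebraic symplectic frame gives a rational map $S\dashrightarrow\mathcal J^k$, which represents the jets of the period map up to $\Sp(\bV)$. Let $\mathcal K_k$ be the closure of the union of the orbits that meet its image. By Rosenlicht's theorem \cite{Ro}, a dense invariant open subset of $\mathcal K_k$ has a geometric quotient $T_k$.

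The dominant map $S\dashrightarrow T_k$ is generically finite for large $k$. If not, then at a very general point of $S$ some tangent vector $v\neq0$ is killed by all these maps. For each $k$, the elements of $\mathfrak{sp}(\bV)$ that move the $k$-jet as $v$ does form a nonempty affine space. These spaces decrease with $k$, so they have a common element. It is nonzero and tangent to the period image to infinite order. This contradicts Lemma~\ref{quadrics}.

Fix such a $k$. Pass to a cover of $S$ with unipotent local monodromies, take the Galois closure over $T_k$, and shrink to obtain $S\to T$.

On any continuation, the jet of $[\Pi]$ transformed by $R^{-1}$ is a meromorphic map to $\mathcal J^k$. Suppose that $[\Pi]$ agrees with the period map on some open set. Then this meromorphic map lands in $\mathcal K_k$, and induces $\nu$. Lifting paths to the cover $S\to T$ continues the identification over the complement of a proper analytic subset.

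Apply this first to $\cD$, where the hypothesis holds by Definition~\ref{mirror}. It follows that the hypothesis holds on the open set shared by $\cD$ and $M$. Now apply it to $M$.
\end{proof}

\subsection{The mirror transition}

We use the following theorem of Koll\'ar-Laza-Sacc\`a-Voisin \cite[Theorem 1.1 and the remarks after it]{KLSV}. Consider a projective family over a curve whose generic fibre is birational to a $K$-trivial variety with canonical singularities. Suppose that a special fibre has a reduced component that is not uniruled. Then, after finite base change, the family has a birational model whose fibres near that point are $K$-trivial with canonical singularities. The special fibre of this model is birational to the given component.

\begin{prop}\label{descent}
Suppose that $X$ has a mirror family, that some $N^X_\beta$ is nonzero, and that $\Pi^Y$ is a reduction of $\Pi^X$. Then $Y$ has a mirror family as in Theorem~\ref{A}.
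\end{prop}

\begin{proof}
\emph{Step 1: the transition locus lies in an algebraic fixed set.}
Use Lemma~\ref{extension}, and choose a Galois-equivariant compactification $\bar S$ with simple normal crossing boundary. Shrink $\Delta\times B$ around a general point of $\{0\}\times B$, and substitute $\xi=\zeta^n$ for a suitable $n$. Then $\nu$ lifts to a holomorphic map
\[\phi:\Delta\times B\to\bar S.\]
It sends $\Delta^*\times B$ into $S$, and identifies $[\Pi]$ with the period map. We may assume that $\phi(\{0\}\times B)$ lies in one open stratum of $\bar S$, which may be $S$ itself. Let $Z$ be its Zariski closure in that stratum. We may assume that $z_0=\phi(0,b_0)$ is a smooth point of $Z$.

There is a Galois automorphism $\gamma$ with $\phi(e^{2\pi\sqrt{-1}/n}\zeta,b)=\gamma\phi(\zeta,b)$. Setting $\zeta=0$ shows that $\gamma$ fixes $Z$ pointwise. For suitable branches, the period map intertwines $\gamma$ and $g$ on the image of $\Delta^*\times B$. This image contains an open set, so the same holds near $z_0$.

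\emph{Step 2: the limit variation on $Z$.}
Let $N_i$ be the logarithms of the local monodromies at $z_0$, and let $m_i>0$ be the contact orders of $\phi$. Put $N=\sum m_iN_i$. Then $g^n=\pm e^N$, and the sign is positive because $g$ fixes $\Pi_0$.

Let $W$ be the weight filtration of $N$, centred at $3$. The $N_i$ act trivially on $\Gr^W$, and the primitive part
\[\mathcal P=\ker N/(\ker N\cap\im N)\subset\Gr^W_3\]
is a polarized complex variation of Hodge structure on the stratum \cite{Sc,CK}.

The vector $\zeta^{-N/2\pi\sqrt{-1}}\,\Pi$ is single-valued with logarithmic growth, so it is holomorphic at $\zeta=0$. Since $\Pi$ converges, its value there is $\Pi_0$. Hence $\Pi_0$ spans the limit Hodge line, and $N\Pi_0=0$. So the limit Hodge line has type $(3,0)$ along the whole stratum. It defines a line $\ell(z)\subset\mathcal P$.

By Step 1, $\ell(\gamma z)=g\,\ell(z)$. For $z\in Z$ near $z_0$, the line $\ell(z)$ is therefore an eigenline of $g$. Its eigenvalue is $1$, by continuity. So it lies in
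\[\mathcal P^g=\bV^g/\bigl(\bV^g\cap\im(g-1)\bigr),\]
which is the quotient of $\bV^g$ by the radical of its symplectic form.

The map $\bV^g\to I^\perp/I$ preserves the forms. It is surjective, because $\cL^Y$ spans its ambient space. Hence $\mathcal P^g\cong I^\perp/I$. It follows that the lines $\ell(z)$ generate a local subsystem $\VV'$ on the smooth locus of $Z$, with fibre $I^\perp/I$.

By Griffiths transversality, the map $z\mapsto\ell(z)$ is isotropic. So its rank is at most $h^{1,1}(Y)$. Its image contains a germ of $\cL^Y$. For general $b_0$, it therefore has constant rank near $z_0$, and its image is that germ. Choose a smooth algebraic subvariety $S'\subset Z$ through $z_0$, of dimension $h^{1,1}(Y)$, transverse to its fibres. Then $\VV'|_{S'}$ has the period map required by Definition~\ref{mirror}.

\emph{Step 3: the family of 3-folds.}
If $S'\subset S$, restrict the given family to $S'$. Otherwise, use \'etale coordinates at $z_0$ to construct an algebraic family of curves in $\bar S$, parametrized by a cover of an open subset of $S'$, that meet the boundary at the points of $S'$ with contact orders $m_i$. Apply semistable reduction over the geometric generic point of $S'$, and spread out. After changing $S'$, we obtain a family of semistable degenerations whose $\Gr^W_3H^3$ contains $\VV'$.

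By the weight spectral sequence \cite{St}, $\Gr^W_3H^3$ is computed from the third cohomology of the components, together with terms from smaller strata. The latter have no part of type $(3,0)$. So exactly one component has a nonzero holomorphic 3-form, and this form generates a variation isomorphic to $\VV'$. The isomorphism respects the pairings up to a nonzero scalar, since $\VV'$ is irreducible. These components form a mirror family of $Y$.

Such a component is not uniruled. By the theorem quoted above, it is birational to a degeneration $Z_0$ of birational models of the mirrors of $X$, with canonical singularities and torsion canonical class. Since $p_g=1$, we have $K_{Z_0}\sim0$. Canonical singularities are Du Bois, so $h^1(\cO)$ is constant in the family, and $Z_0$ is Calabi-Yau.
\end{proof}

\begin{thm}\label{main}
Let $X\searrow Y$ be a conifold transition, a primitive Type II transition, or a simple transition. If $X$ has a mirror family, then $Y$ has a mirror family. Up to birational equivalence, its members are Calabi-Yau degenerations, with canonical singularities, of members of the mirror family of $X$.
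\end{thm}

\begin{proof}
By Theorems~\ref{conifold} and~\ref{global} and Proposition~\ref{descent}, it suffices to find one nonzero invariant of $X$. For a conifold transition, take the class of an exceptional curve. In the other cases, take a contracted $(-1)$-curve of some $E_j$; all contributions to its class are positive. The only surface without such a curve is $\PP^1\times\PP^1$, where each ruling contributes $-2$.
\end{proof}

\begin{remark}
Let $Y^\vee\to Z_0$ be a crepant terminalization. Then $Y^\vee$ contracts to $Z_0$, and $Z_0$ deforms to a model of $X^\vee$. This is the reversed transition of Morrison's conjecture. When $g$ has finite order, the argument does not show that $Z_0$ is singular.
\end{remark}

\begin{cor}\label{chain}
Let $X$ be a smooth Batyrev hypersurface of dimension three whose second cohomology is spanned by toric divisors. Let $Y$ be obtained from $X$ by a finite sequence of transitions as in Theorem~\ref{main}. Then $Y$ has a mirror family. In particular, the quantum connection of $Y$ is a summand of a Gauss-Manin connection, after a change of coordinates.
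\end{cor}

\begin{proof}
By the mirror theorem \cite{Gi}, in the form of \cite[Section 6]{Ir}, the ambient part of the quantum connection of $X$ is the residual variation of Hodge structure of Batyrev's family. Under our hypothesis the ambient part is all of the even cohomology. So a slice of that family is a mirror family of $X$. Now apply Theorem~\ref{main} repeatedly.
\end{proof}

\end{document}
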